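\documentclass[reqno,10pt,a4paper]{amsart}

\usepackage[margin=0.9in]{geometry}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\scal}{scal}
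\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[A sharp curvature inequality for positive Einstein manifolds]{A sharp curvature inequality for positive Einstein manifolds, and inhomogeneous examples of positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Einstein $n$-manifold with $\sec \leq 1$ and $\ric \geq (5n-8)/8$ is covered by a round sphere or by the complex, quaternionic or Cayley projective plane.
No lower bound on the sectional curvature is assumed.
This settles a conjecture of Xu and Gu in all dimensions up to sixteen, the dimension in which their constant is attained.
In the opposite direction, we construct inhomogeneous Einstein metrics of positive sectional curvature on infinitely many Bazaikin spaces.
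\end{abstract}

\maketitle

\section{Introduction}

We prove a sharp inequality between the Einstein constant and the largest sectional curvature of a closed Einstein manifold. It holds in every dimension, and its equality cases are exactly the projective planes over $\C$, $\mathbb{H}$ and $\mathbb{O}$.
We also show that, in dimension thirteen, there are infinitely many simply-connected Einstein manifolds of positive sectional curvature which are not homogeneous.

Our starting point is the work of Manea and Reznikov \cite{MR}, who establish a sharp Hessian inequality for Green's functions of Einstein manifolds with positive sectional curvature, and who observe that every simply-connected example known to them is homogeneous.
This leads to the classical problem of determining which manifolds belong to that class.
In dimension four, a complete classification was recently announced in \cite{OAI} (cf.~also \cite{Cheng, GM}).
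In higher dimensions much less is known, and our two results address the problem from either side.

\subsection{The sharp curvature inequality}
Our main result is the following.

\begin{theorem} \label{th: main}
Suppose that $(M, g)$ is closed and connected, of dimension $n \geq 4$, and that $\ric = \rho g$ with $\rho > 0$. Denote by $K$ the maximum of its sectional curvature.

Then either $g$ has constant curvature, or
\begin{equation} \label{eq: main}
    \rho \leq \frac{5n - 8}{8} \, K.
\end{equation}
Moreover, \eqref{eq: main} is an equality if and only if the universal cover of $(M, g)$ is homothetic to $\mathbb{CP}^2$, $\mathbb{HP}^2$ or $\mathbb{OP}^2$ with its symmetric metric.
\end{theorem}

The constant is explained by the model spaces.
On a projective plane of dimension $n$, the Jacobi operator of a unit vector has the eigenvalue $K$ with multiplicity $n/2 - 1$ and the eigenvalue $K/4$ with multiplicity $n/2$, and these add up to $(5n-8)K/8$.
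On the round sphere, $\rho = (n-1)K$.
Theorem \ref{th: main} says that the ratio $\rho/K$ takes no value strictly between $(5n-8)/8$ and $n - 1$.

Rigidity theorems for Einstein metrics go back to Berger \cite{BergerEinstein}, for pinched sectional curvature, and to Tachibana \cite{Tachibana}, for positive curvature operator; Brendle \cite{Brendle} extended them to non-negative isotropic curvature.
Theorem \ref{th: main} is of a different kind, because it constrains the sectional curvature only from above.
In this setting, Xu and Gu \cite{XG} proved that $g$ has constant curvature if $\rho > \sigma_n (n-1) K$, for explicit constants $\sigma_n$ with $1 - \sigma_n$ of order $1/n$.
They conjectured that $\sigma_n$ may be replaced by $3/5$, the value on the Cayley plane.
Since $(5n-8)/(8(n-1))$ increases to $5/8$ and equals $3/5$ when $n = 16$, we obtain the following.

\begin{corollary} \label{cllr: XG}
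In the setting of Theorem \ref{th: main}, $g$ has constant curvature in each of these cases:
\begin{enumerate}
    \item[(i)] $4 \leq n \leq 16$ and $\rho > \frac35 (n-1) K$;
    \item[(ii)] $n \geq 4$ is arbitrary and $\rho \geq \frac58 (n-1) K$.
\end{enumerate}
\end{corollary}

For $n \geq 17$ we do not reach the conjectured constant: ours lies between $0.6$ and $0.625$.
To our knowledge, no constant smaller than one and independent of the dimension was available before.
For $n = 4$, Theorem \ref{th: main} is due to Costa \cite{Costa}, and it has been improved with the help of four-dimensional integral formulae (cf.~\cite{CaoTran}).
Sphere theorems with a topological conclusion, under an upper sectional and a lower Ricci curvature bound, may be found in \cite{Shen}.

\subsection{The proof of the sharp curvature inequality}
As in \cite{MR}, the proof rests on the maximum principle for the largest eigenvalue of a symmetric tensor.
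The new point is to apply it to two tensors built from the Weyl curvature $W$, at two possibly different points, and to play the results against each other.

Let $\lambda$ be the largest eigenvalue, over all of $M$, of $W$ acting on symmetric two-tensors. Let $\mu$ be a suitable multiple of the largest eigenvalue of the quadratic form $X \mapsto \|W(X, \cdot, \cdot, \cdot)\|^2$.
Suppose that $\rho \geq (5n-8)K/8$.
At a point where $\lambda$ is attained, a sum of squares identity gives $\mu \geq \lambda$.
At a point where $\mu$ is attained, we express the reaction term through the third moment of the Jacobi operators, and the bound $\sec \leq K$ gives $\mu \leq \lambda$.
Hence every inequality used is an equality, and this identifies the projective planes.

Two of the ingredients are classical. The bound for $\lambda$ in Lemma \ref{lemma: eigentensor} is Fujitani's (cf.~\cite[Chapter 12]{Besse}), and the traced form of the moment identities in Lemma \ref{lemma: cubic} is familiar from the theory of harmonic manifolds (cf.~\cite[Chapter 6]{BesseGeodesics}).

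\subsection{Inhomogeneous Einstein metrics of positive curvature}
We now turn to examples.
Let $q = (q_1, \cdots, q_5)$ be positive odd integers with $\gcd(q_i + q_j, q_k + q_l) = 2$ for all distinct $i, j, k, l$.
The circle action
\begin{equation} \label{eq: bazaikin action}
    z \cdot [A] := \big[ \diag(z^{q_1}, \cdots, z^{q_5}) \, A \, \diag(1, 1, 1, 1, z^{-q_1 - \cdots - q_5}) \big]
\end{equation}
on $\SU(5)/\Sp(2)$ is then free modulo its kernel. The quotient is a closed, simply-connected thirteen-manifold, the \emph{Bazaikin space} $B_q$ (cf.~\cite{Bazaikin, FZ}).
For $q = (1, \cdots, 1)$, it is the Berger space $B^{13} = \SU(5)/(\Sp(2) \cdot S^1)$.

\begin{theorem} \label{th: bazaikin}
There are constants $\varepsilon, \delta > 0$ so that every Bazaikin space $B_q$ with $\max_i q_i < (1 + \varepsilon) \min_i q_i$ carries an Einstein metric with $\delta \leq \sec \leq 1$.

These manifolds represent infinitely many homotopy types. Apart from $B^{13}$, none of them is homotopy equivalent to a homogeneous space of positive sectional curvature.
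\end{theorem}

In dimension seven, inhomogeneous examples can already be extracted from the literature. The second Einstein metrics on the $3$-Sasakian Eschenburg spaces of \cite{BGM} converge locally to one of the positively curved metrics of \cite{Wilking} as the ratios of the weights tend to one (cf.~also \cite{Dearricott}).
That construction is not available in dimension thirteen.
Instead, we move the circle \eqref{eq: bazaikin action} inside a torus and solve the Einstein equation by the implicit function theorem; for this reason, $\varepsilon$ is not explicit.
Moving a circle inside a torus is a known device in the study of pinching (cf.~\cite{Puttmann, PT}), and it also underlies the twist construction of \cite{Swann}.
The main work here is to show that a positively curved Einstein metric on $B^{13}$ has no infinitesimal deformations.

\subsection{Organization of the paper}
Theorem \ref{th: main} is proved in Section \ref{sec: inequality}, and Theorem \ref{th: bazaikin} in Section \ref{sec: bazaikin}; the two sections are independent.
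The computations on the Berger space are carried out in Appendix \ref{sec: berger}.

\section{The sharp curvature inequality} \label{sec: inequality}

Throughout this section, $(M, g)$ is as in Theorem \ref{th: main} and does not have constant curvature.
We first fix our conventions.
We put $R(X, Y) := [\nabla_X, \nabla_Y] - \nabla_{[X, Y]}$ and, in an orthonormal basis, $R_{ijkl} := \langle R(e_i, e_j) e_l, e_k \rangle$, so that $R_{ijij}$ is a sectional curvature.
The Laplacian $\Delta$ is non-positive, and the squared norm of a tensor is the sum of the squares of all its components.

With $\kappa := \rho/(n-1)$, the Weyl tensor is $W_{ijkl} = R_{ijkl} - \kappa(\delta_{ik} \delta_{jl} - \delta_{il} \delta_{jk})$.
Since $\kappa$ is the average of the sectional curvatures at each point, we have $K > \kappa$, and we rescale $g$ so that $K - \kappa = 1$.
Then
\begin{equation} \label{eq: upper bound}
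    W(X, Y, X, Y) \leq \|X\|^2 \|Y\|^2 - \langle X, Y \rangle^2
\end{equation}
for all $X$ and $Y$, and \eqref{eq: main} is equivalent to
\begin{equation} \label{eq: rho star}
    \rho \leq \rho_* := \frac{(n-1)(5n-8)}{3n}.
\end{equation}

The curvature tensor of an Einstein metric satisfies $\Delta R = 2 \rho R - 2 Q(R)$ (cf.~\cite{Brendle}), where
\[
Q(R)_{ijkl} := \sum_{p, q} \left( \frac12 R_{ijpq} R_{klpq} + R_{ipkq} R_{jplq} - R_{iplq} R_{jpkq} \right).
\]
As $W$ is trace-free, $Q(R)_{ijkl} = Q(W)_{ijkl} + (n-1) \kappa^2 (\delta_{ik} \delta_{jl} - \delta_{il} \delta_{jk})$. Writing $Q := Q(W)$, we obtain
\begin{equation} \label{eq: Delta W}
    \Delta W = 2 \rho W - 2 Q.
\end{equation}
We will use the first Bianchi identity in the form
\begin{equation} \label{eq: bianchi}
    W_{ikjl} - W_{iljk} = W_{ijkl}.
\end{equation}

Let $\cW$ act on two-tensors by $(\cW E)_{ik} := \sum_{j, l} W_{ijkl} E_{jl}$.
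This operator is self-adjoint, commutes with transposition and annihilates $g$, so its values are trace-free.
By \eqref{eq: bianchi}, if $E$ is skew-symmetric, then
\begin{equation} \label{eq: W on forms}
    \sum_{k, l} W_{ijkl} E_{kl} = 2 (\cW E)_{ij}.
\end{equation}
Denote by $\lambda$ the maximum over $M$ of the largest eigenvalue of $\cW$ on symmetric two-tensors.
On these tensors $\cW$ has trace zero, and it determines $W$ because $\langle \cW(Y \otimes Y), X \otimes X \rangle = W(X, Y, X, Y)$. Hence $\lambda > 0$.
Finally, define
\begin{equation} \label{eq: B and mu}
    B(X) := \|W(X, \cdot, \cdot, \cdot)\|^2, \qquad c_n := \frac{2(n-1)(n+2)}{3n}, \qquad w(X) := \frac{B(X)}{c_n},
\end{equation}
and let $\mu$ be the maximum of $w$ over the unit tangent bundle of $M$.

We begin with the algebraic estimate that will be used at a point where $\lambda$ is attained.

\begin{lemma} \label{lemma: eigentensor}
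Let $h$ be a symmetric two-tensor at a point of $M$, with $\|h\| = 1$ and $\cW h = \lambda h$. Let $(e_i)$ be an orthonormal basis in which $h = \diag(h_1, \cdots, h_n)$.

Then $\lambda \leq n - 2$, and
\begin{equation} \label{eq: Q on eigentensor}
    \sum_{i, j} Q_{ijij} h_i h_j \leq \frac{(n-1)(n-4)}{n(n-2)} \lambda^2 + \sum_i h_i^2 B(e_i).
\end{equation}
If equality holds in \eqref{eq: Q on eigentensor}, then all the $h_i$ are non-zero.
\end{lemma}

\begin{proof}
Put $k_{ij} := W_{ijij}$. We have $\sum_i h_i = 0$, $\sum_j k_{ij} = 0$ and $\sum_j k_{ij} h_j = \lambda h_i$.
Therefore, by \eqref{eq: upper bound},
\[
\lambda = \frac12 \sum_{i \neq j} k_{ij} (h_i + h_j)^2 \leq \frac12 \sum_{i \neq j} (h_i + h_j)^2 = n - 2.
\]

Squaring \eqref{eq: bianchi} gives $-\sum_{p,q} W_{ipjq} W_{jpiq} = \sum_{p,q} (\frac12 W_{ijpq}^2 - W_{ipjq}^2)$. Inserting this into the definition of $Q$, we find
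\begin{equation} \label{eq: Q and D}
    \sum_{i, j} Q_{ijij} h_i h_j = \|\cW h\|^2 + \sum_{i,j,k,l} W_{ijkl}^2 (h_i h_j - h_i h_k) = \lambda^2 + \sum_i h_i^2 B(e_i) - D.
\end{equation}
Here $D := N_0 - N_1 + N_2$, where $N_0$, $N_1$ and $N_2$ are the sums of $W_{ijkl}^2$ weighted by $h_i^2$, $h_i h_j$ and $h_i h_k$, respectively.
We claim that
\begin{equation} \label{eq: sum of squares}
    16 D = \sum_{i,j,k,l} (h_i + h_j + h_k + h_l)^2 W_{ijkl}^2 + \sum_{i,j,k,l} (h_i + h_j - h_k - h_l)^2 (W_{ikjl} + W_{iljk})^2.
\end{equation}
Indeed, the first sum equals $4N_0 + 4N_1 + 8N_2$.
By \eqref{eq: bianchi}, we have $(W_{ikjl} + W_{iljk})^2 = 2W_{ikjl}^2 + 2W_{iljk}^2 - W_{ijkl}^2$, so the second sum equals $4(4N_0 - 4N_1) - (4N_0 + 4N_1 - 8N_2)$. This proves the claim.

In the first sum of \eqref{eq: sum of squares}, keep only the terms with $\{k, l\} = \{i, j\}$. In the second, keep only those with $j = i$ and $l = k$.
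This gives
\begin{equation} \label{eq: D lower bound}
    D \geq \sum_{i \neq j} k_{ij}^2 \left( \frac12 (h_i + h_j)^2 + (h_i - h_j)^2 \right) = 2 \sum_{i \neq j} k_{ij}^2 h_i^2 + \frac12 \sum_{i \neq j} k_{ij}^2 (h_i - h_j)^2.
\end{equation}
To bound the last two sums, we apply the Cauchy--Schwarz inequality to the identities
\begin{align}
    \sum_{i \neq j} k_{ij} h_i \left( h_j + \frac{h_i}{n-1} \right) &= \lambda, & \sum_{i \neq j} \left( h_j + \frac{h_i}{n-1} \right)^2 &= \frac{n(n-2)}{n-1}, \label{eq: first CS} \\
    \sum_{i \neq j} k_{ij} (h_i - h_j)^2 &= -2\lambda, & \sum_{i \neq j} (h_i - h_j)^2 &= 2n. \nonumber
\end{align}
It follows that
\[
D \geq \frac{2(n-1)}{n(n-2)} \lambda^2 + \frac{1}{n} \lambda^2 = \lambda^2 - \frac{(n-1)(n-4)}{n(n-2)} \lambda^2.
\]
Together with \eqref{eq: Q and D}, this is \eqref{eq: Q on eigentensor}.

If equality holds, then, by \eqref{eq: first CS}, there is $c > 0$ with $k_{ij} h_i = c(h_j + h_i/(n-1))$ for all $i \neq j$.
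If one of the $h_i$ vanished, then all of them would, which is impossible.
\end{proof}

The maximum principle now gives the first half of the argument.

\begin{corollary} \label{cllr: mu geq lambda}
If $\rho \geq \rho_*$, then $\mu \geq \lambda$.
If, in addition, $\mu = \lambda$, then there is a point of $M$ at which $w(X) = \mu$ for every unit vector $X$.
\end{corollary}

\begin{proof}
Choose a point $p$ at which $\lambda$ is attained, and let $h$ be as in Lemma \ref{lemma: eigentensor}. Extend $h$ by parallel transport along the geodesics leaving $p$, so that $\nabla h = 0$ and $\Delta h = 0$ at $p$.
The smooth function $\langle \cW h, h \rangle$ has a maximum at $p$, so \eqref{eq: Delta W} gives $\rho \lambda \leq \sum_{i,j} Q_{ijij} h_i h_j$.
By Lemma \ref{lemma: eigentensor}, and since $n \geq 4$,
\[
c_n \mu \geq \sum_i h_i^2 B(e_i) \geq \lambda \left( \rho - \frac{(n-1)(n-4)}{n(n-2)} \lambda \right) \geq \lambda \left( \rho_* - \frac{(n-1)(n-4)}{n} \right) = c_n \lambda.
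\]
If $\mu = \lambda$, then \eqref{eq: Q on eigentensor} is an equality, so no $h_i$ vanishes and $w(e_i) = \mu$ for all $i$.
The non-negative quadratic form $\mu \|X\|^2 - w(X)$ then has trace zero at $p$, and so it vanishes there.
\end{proof}

Our next goal is a differential inequality for $B$.
Fix a point of $M$, a unit vector $X$ and an orthonormal basis $(e_a)$ at that point, and write $W_{0jkl} := W(X, e_j, e_k, e_l)$.
Let $M_a := \cW(X \otimes e_a)$, so that $(M_a)_{ik} = W_{0iak}$, and denote by $S_a$ and $A_a$ its symmetric and skew-symmetric parts.
By \eqref{eq: bianchi}, $2(A_a)_{ik} = W_{0aik}$, and hence
\begin{equation} \label{eq: norms of A and S}
    \sum_a \|A_a\|^2 = \frac14 B(X), \qquad \sum_a \|S_a\|^2 = \frac34 B(X).
\end{equation}
All the cubic expressions that we need are combinations of the two numbers
\[
\alpha := \sum_a \langle \cW A_a, A_a \rangle, \qquad \sigma := \sum_a \langle \cW S_a, S_a \rangle.
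\]
For a unit vector $Y$, let $W_Y := \cW(Y \otimes Y)$ be the Jacobi operator of $W$, and denote by $\avg$ the average over all such $Y$.

\begin{lemma} \label{lemma: cubic}
With the above notation, we have $\sum_{j,k,l} Q_{0jkl} W_{0jkl} = 6 \alpha + 2 \sigma$, and
\[
\avg \langle W_Y X, X \rangle = 0, \qquad \avg \langle W_Y^2 X, X \rangle = \frac{3 B(X)}{2n(n+2)}, \qquad \avg \langle W_Y^3 X, X \rangle = \frac{27 \alpha - \sigma}{n(n+2)(n+4)}.
\]
\end{lemma}

\begin{proof}
In this proof, repeated indices are summed.
By the definition of $Q$,
\[
Q_{0jkl} W_{0jkl} = \frac12 W_{0jpq} W_{klpq} W_{0jkl} + 2 W_{0pkq} W_{jplq} W_{0jkl}.
\]
The first term is $4 \alpha$ by \eqref{eq: W on forms}, and the second is $2 \langle \cW M_k, M_k \rangle = 2(\alpha + \sigma)$.

If $E_1$, $E_2$ and $E_3$ are trace-free symmetric matrices, then $\avg \langle E_1 Y, Y \rangle = 0$, and
\[
\avg \prod_{r=1}^2 \langle E_r Y, Y \rangle = \frac{2 \tr(E_1 E_2)}{n(n+2)}, \qquad \avg \prod_{r=1}^3 \langle E_r Y, Y \rangle = \frac{8 \tr(E_1 E_2 E_3)}{n(n+2)(n+4)}.
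\]
Each entry of $W_Y$ is a trace-free quadratic form in $Y$, and $\langle W_Y X, e_i \rangle = \langle S_i Y, Y \rangle$.
With \eqref{eq: norms of A and S}, this gives the first two averages. It also gives
\[
n(n+2)(n+4) \avg \langle W_Y^3 X, X \rangle = 4 (W_{ickd} + W_{idkc}) (T_a)_{ic} (T_a)_{kd},
\]
where $(T_a)_{ic} := (S_i)_{ac} = \frac12 (W_{0aic} + W_{0cia})$.
Since $W_{0aic} = 2(A_a)_{ic}$ and $W_{0cia} = -(M_a)_{ci}$, we have $T_a = \frac32 A_a - \frac12 S_a$.
Consequently,
\[
W_{ickd} (T_a)_{ic} (T_a)_{kd} = \frac92 \alpha, \qquad W_{idkc} (T_a)_{ic} (T_a)_{kd} = - \langle T_a, \cW(T_a^{\top}) \rangle = \frac94 \alpha - \frac14 \sigma,
\]
and the last identity follows.
\end{proof}

We can now bound $27\alpha - \sigma$ using the sectional curvature, and $\sigma$ using $\lambda$.
It is essential that both bounds improve as $w(X)$ grows.

\begin{lemma} \label{lemma: cubic bounds}
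Writing $B = B(X)$ and $w = w(X)$, we have
\begin{equation} \label{eq: cubic bounds}
    27 \alpha - \sigma \leq \frac32 (n + 4) \left( 1 - \frac{w}{n} \right) B, \qquad \sigma \leq \frac34 \left( \lambda - \frac{w}{\lambda} \right) B.
\end{equation}
If the first of these is an equality, then $(\Id - Y \otimes Y - W_Y)(W_Y X + \frac{w}{n} X) = 0$ for every unit vector $Y$.
\end{lemma}

\begin{proof}
By \eqref{eq: upper bound}, the operator $P_Y := \Id - Y \otimes Y - W_Y$ is non-negative.
Put $t_r := \avg \langle W_Y^r X, X \rangle$, $c := w/n$ and $Z := W_Y X + cX$.
By Lemma \ref{lemma: cubic} and \eqref{eq: B and mu}, we have $t_1 = 0$ and $t_2 = (n-1)c/n$. Therefore
\[
0 \leq \avg \langle P_Y Z, Z \rangle = t_2 + \frac{n-1}{n} c^2 - t_3 - 2 c t_2 = (1 - c) t_2 - t_3.
\]
By Lemma \ref{lemma: cubic}, this is the first inequality, and equality forces $P_Y Z = 0$ for all $Y$.

For the second inequality, let $E_a$ be the trace-free symmetric part of $X \otimes e_a$.
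Then $\cW E_a = S_a$, $\sum_a \langle S_a, E_a \rangle = 0$, and $\sum_a \|E_a\|^2 = \frac{n+1}{2} - \frac1n = \frac34 c_n$.
Since $\lambda - \cW$ is non-negative on symmetric tensors, for every $b \in \R$ we have
\[
0 \leq \sum_a \langle (\lambda - \cW)(S_a + b E_a), S_a + b E_a \rangle = \frac34 \lambda (B + b^2 c_n) - \sigma - \frac32 b B.
\]
It remains to take $b = w/\lambda$.
\end{proof}

In the next statement, $B$ is regarded as a symmetric two-tensor, and $(\Delta B)(X)$ is the value of its Laplacian on $(X, X)$.

\begin{corollary} \label{cllr: Delta B}
Put $C := (n+4)/n + 5/\lambda$. For every unit vector $X$, we have
\begin{equation} \label{eq: Delta B}
\begin{split}
    \frac12 (\Delta B)(X) &\geq \|(\nabla W)(X, \cdot, \cdot, \cdot)\|^2 \\
    &\quad + \frac23 B(X) \left( 3(\rho - \rho_*) + \frac{4(n-1)}{n} (n - 2 - \lambda) + C (w(X) - \lambda) \right).
\end{split}
\end{equation}
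If equality holds, then both inequalities in \eqref{eq: cubic bounds} are equalities.
\end{corollary}

\begin{proof}
By \eqref{eq: Delta W} and Lemma \ref{lemma: cubic},
\[
\frac12 (\Delta B)(X) = \|(\nabla W)(X, \cdot, \cdot, \cdot)\|^2 + 2 \rho B - 2(6 \alpha + 2 \sigma).
\]
By Lemma \ref{lemma: cubic bounds},
\[
6 \alpha + 2 \sigma = \frac29 (27 \alpha - \sigma) + \frac{20}{9} \sigma \leq \frac{B}{3} (n + 4 + 5 \lambda - C w).
\]
The result follows because $n + 4 + 5\lambda - C\lambda = 3 \rho_* - \frac{4(n-1)}{n}(n - 2 - \lambda)$.
\end{proof}

We now combine the two corollaries.

\begin{proof}[Proof of Theorem \ref{th: main}]
Equality in \eqref{eq: main} holds on the three projective planes, as noted in the introduction, and it fails in constant curvature.
By \eqref{eq: rho star}, it thus suffices to assume that $\rho \geq \rho_*$, and to prove that $\rho = \rho_*$ and that $M$ is covered by a projective plane.

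Let $X$ be a unit vector with $w(X) = \mu$.
Extending $X$ by radial parallel transport, we see that $(\Delta B)(X) \leq 0$.
On the other hand, $B(X) > 0$, and the three terms in the large bracket of \eqref{eq: Delta B} are non-negative, by our assumption, Lemma \ref{lemma: eigentensor} and Corollary \ref{cllr: mu geq lambda}, respectively.
They must all vanish, so
\begin{equation} \label{eq: equalities}
    \rho = \rho_*, \qquad \mu = \lambda = n - 2.
\end{equation}
This proves \eqref{eq: main}.

For the rigidity statement, consider the smooth function $u := n \mu - \|W\|^2/c_n = \sum_i (\mu - w(e_i))$, where $(e_i)$ is any orthonormal basis.
It is non-negative, and it vanishes at some point by Corollary \ref{cllr: mu geq lambda}.
Summing \eqref{eq: Delta B} over $(e_i)$, and using \eqref{eq: equalities} and $B(e_i) \leq c_n \mu$, we obtain
\[
- \frac{c_n}{2} \Delta u \geq \|\nabla W\|^2 - \frac23 C c_n \mu \, u.
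\]
The strong maximum principle gives $u \equiv 0$, and hence $\nabla W = 0$.
Thus $g$ is locally symmetric, $w(X) = n - 2$ for every unit vector $X$, and \eqref{eq: Delta B} is always an equality.

By Lemma \ref{lemma: cubic bounds}, it follows that $(\Id - W_Y)(W_Y + \frac{n-2}{n} \Id) = 0$ on $Y^\perp$, for every unit vector $Y$.
As $W_Y$ is trace-free, its eigenvalues $1$ and $-(n-2)/n$ on $Y^\perp$ have multiplicities $n/2 - 1$ and $n/2$.
Adding $\kappa = (5n-8)/(3n)$, we see that the Jacobi operators of $g$ have the eigenvalues $K$ and $K/4$ with these multiplicities.
The universal cover of $M$ is therefore a compact symmetric space of rank one and of non-constant curvature, that is, a projective space over $\mathbb{K} \in \{\C, \mathbb{H}, \mathbb{O}\}$.
On such a space, $K$ has multiplicity $\dim_\R \mathbb{K} - 1$. Hence $n = 2 \dim_\R \mathbb{K}$, and the space is a projective plane.
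\end{proof}

\section{Einstein metrics on Bazaikin spaces} \label{sec: bazaikin}

In this section, we prove Theorem \ref{th: bazaikin}.
For an Einstein metric, put $\Delta_E := \nabla^* \nabla - 2 \mathring{R}$, where $(\mathring{R} h)_{ik} := \sum_{j,l} R_{ijkl} h_{jl}$.
We call the metric \emph{non-degenerate} if $\Delta_E$ is injective on symmetric two-tensors that are trace-free and divergence-free.
We first show that such a metric on a circle quotient persists when the circle is moved.

Let a torus $T$ act on a closed, connected, oriented manifold $P$ of dimension $n + 1 \geq 4$, and regard the elements of its Lie algebra $\mathfrak{t}$ as vector fields on $P$.
We call $\xi \in \mathfrak{t}$ \emph{regular} if its orbits are the fibres of a principal circle bundle $P \to M_\xi$.

\begin{proposition} \label{prop: moving the circle}
Let $\xi_0 \in \mathfrak{t}$ be regular, and let $g_0$ be a non-degenerate, $T$-invariant Einstein metric on $M := M_{\xi_0}$, with Einstein constant $\rho > 0$ and with $k_1 < \sec < k_2$.

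Then, for every regular $\xi$ close enough to $\xi_0$, the manifold $M_\xi$ carries an Einstein metric with $k_1 < \sec < k_2$.
\end{proposition}

\begin{proof}
We start by rewriting the Einstein equation of $M_\xi$ on the fixed manifold $M$.
Let $\pi : P \to M$ be the projection, and let $\eta$ be a $T$-invariant one-form with $\eta(\xi_0) = 1$.
For any $\xi$ near $\xi_0$, regular or not, we have $\eta(\xi) > 0$, and so $\pi^* TM \simeq \ker \eta \simeq TP/\R \xi$.
This identifies $T$-invariant tensor fields on $M$ with $T$-invariant tensors on the bundle $TP/\R\xi$, and the latter descend to the local orbit spaces of $\xi$.
Any natural differential operator may thus be computed on these orbit spaces, and the result read as a $T$-invariant tensor field on $M$. We mark this with a subscript $\xi$.

To see how this depends on $\xi$, cover $M$ by finitely many balls $O$ whose closures carry sections $\iota$ of $\pi$.
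As $\iota(O)$ is transverse to $\xi$, we may use $O$ as a local orbit space. The tensor induced on it by a tensor $s$ on $M$ is $F_\xi^* s$, where
\[
F_\xi v := v - \frac{\eta(\iota_* v)}{\eta(\xi)} \pi_* \xi.
\]
This automorphism of $TO$ is smooth in $\xi$, and $F_{\xi_0} = \Id$.
In particular, if $\cE(g) := \ric - \frac12 \scal \cdot g + \frac{n-2}{2} \rho g$, then $\cE_\xi(g) = (F_\xi^{-1})^* \cE(F_\xi^* g)$ on $O$. This is a quasilinear operator whose coefficients are smooth in $\xi$.

Put $\cD X := \mathcal{L}_X g_0$, and consider the equation
\begin{equation} \label{eq: gauged equation}
    \cE_\xi(g) + \cD \cD^* (g - g_0) = 0
\end{equation}
for $T$-invariant metrics $g$ of class $C^{3, \gamma}$.
Its linearization in $g$ at $(\xi_0, g_0)$ is $L + \cD \cD^*$, where the linearization $L$ of $\cE$ is formally self-adjoint and satisfies $\cD^* L = 0$ (cf.~\cite[Chapter 12]{Besse}).
At a unit covector $\nu$, the symbol of $L$ is $h \mapsto \frac12 (h^\perp - (\tr h^\perp) g_0^\perp)$, where $\perp$ denotes restriction to $\nu^\perp$.
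The symbol of $\cD \cD^*$ vanishes on $\Sym^2 \nu^\perp$ and is positive on its orthogonal complement.
Hence $L + \cD \cD^*$ is elliptic.

If $h$ lies in its kernel, then applying $\cD^*$ gives $\cD^* h = 0$, and so $Lh = 0$.
The trace of the last equation is $\Delta \tr h + \rho \tr h = 0$, so $\tr h = 0$ by Lichnerowicz's eigenvalue estimate.
Then $\Delta_E h = 2Lh = 0$, and $h = 0$.
The linearization is therefore invertible, and it commutes with $T$.
By the implicit function theorem, \eqref{eq: gauged equation} has $T$-invariant solutions $g_\xi$, with $g_\xi \to g_0$ in $C^{3, \gamma}$ as $\xi \to \xi_0$. They are smooth by elliptic regularity.

It remains to remove the gauge term.
By \eqref{eq: gauged equation}, we have $\cE_\xi(g_\xi) = \cD X$ for a $T$-invariant vector field $X$. We may choose $X$ orthogonal to the Killing fields of $g_0$, and then $\|X\|_{H^1} \leq C_0 \|\cD X\|_{L^2}$ by Korn's inequality, with $C_0$ depending only on $g_0$.
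On the local orbit spaces of $\xi$, the contracted Bianchi identity gives
\[
\langle \cE(g_\xi), \mathcal{L}_X g_\xi \rangle \vol_{g_\xi} = d \omega, \qquad \omega := 2 \, (\cE(g_\xi) X) \,\lrcorner\, \vol_{g_\xi}.
\]
The forms $\omega$ pull back to a global form on $P$ which is annihilated by $\xi$.
With $\eta_\xi := \eta/\eta(\xi)$, the top-degree form $d\eta_\xi \wedge \omega$ is also annihilated by $\xi$, so it is zero. Hence $\int_P \eta_\xi \wedge d\omega = 0$.
Since $(\mathcal{L}_X g_\xi)_\xi = \cD X + o(1)(\|X\| + \|\nabla X\|)$ as $\xi \to \xi_0$, this identity yields
\[
\|\cD X\|_{L^2}^2 \leq o(1) \|\cD X\|_{L^2} \|X\|_{H^1} \leq o(1) \|\cD X\|_{L^2}^2.
\]
Thus $\cE_\xi(g_\xi) = 0$ for $\xi$ close to $\xi_0$.
If $\xi$ is regular, then $g_\xi$ defines an Einstein metric on $M_\xi$.
It is locally isometric to the metrics $F_\xi^* g_\xi$, which converge to $g_0$ in $C^2$, and this gives the curvature bounds.
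\end{proof}

\begin{proof}[Proof of Theorem \ref{th: bazaikin}]
Let the diagonal torus $T \subset \mathrm{U}(5)$ act on $P := \SU(5)/\Sp(2)$ by
\[
a \cdot [A] := [a A \diag(1, 1, 1, 1, \det a)^{-1}].
\]
The vector $q \in \R^5 \simeq \mathfrak{t}$ generates the action \eqref{eq: bazaikin action}.
For $\xi_0 = (1, \cdots, 1)$ we have $M_{\xi_0} = B^{13}$, on which $T$ acts by left translations of $\SU(5)$.
By Theorem \ref{th: berger} below, $B^{13}$ has a non-degenerate, $\SU(5)$-invariant Einstein metric of positive sectional curvature.
Applying Proposition \ref{prop: moving the circle} to $\xi = q/\min_i q_i$ and rescaling, we obtain the first statement.

The group $H^6(B_q; \Z)$ is finite, of order $(\sigma_1 \sigma_2 - \sigma_3)/8$, where the $\sigma_r$ are the elementary symmetric functions of $q$ (cf.~\cite{Bazaikin, FZ}).
As $\sigma_1 \sigma_2 - \sigma_3 = \sum_{i \neq j} q_i^2 q_j + 2\sigma_3$, this order is larger than five unless $q = (1, \cdots, 1)$.
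The only simply-connected homogeneous thirteen-manifolds of positive curvature are $S^{13}$ and $B^{13}$ (cf.~\cite{WZ}), for which the order is one and five, respectively.
Finally, $q = (r, r, r, r + 2, r + 4)$ satisfies the hypotheses of the theorem for every large $r$ coprime to six, and the order tends to infinity with $r$.
\end{proof}

\appendix

\section{The Einstein operator of the Berger space} \label{sec: berger}

This appendix is devoted to the following result.

\begin{theorem} \label{th: berger}
The space $B^{13}$ has an $\SU(5)$-invariant Einstein metric of positive sectional curvature for which $\Delta_E$ is injective on all trace-free symmetric two-tensors.
\end{theorem}

Put $G := \SU(5)$ and $H := \Sp(2) \cdot S^1$, and give $\mathfrak{g}$ the inner product $\langle X, Y \rangle_0 := -\tr(XY)$.
We have orthogonal decompositions $\mathfrak{g} = \fk \oplus \fp$ and $\fk = \fh \oplus \fm$, with $\fk \simeq \mathfrak{u}(4)$ and $\fp \simeq \C^4$, and both $(\mathfrak{g}, \fk)$ and $(\fk, \fh)$ are symmetric pairs.
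We identify an element of $\fk$ with its action on $\fp$.
Let $I$ be the complex structure of $\fp$.
There are anticommuting Hermitian involutions $\gamma_1, \cdots, \gamma_5$ of $\fp$ so that, with $J_a := I \gamma_a$, the elements $J_a/2$ form an orthonormal basis of $\fm$, and the products $J_a J_b$ with $a < b$ span $\mathfrak{sp}(2)$.

For $t > 0$, consider the invariant metric $g_t = g_\fm + g_\fp$, which equals $t \langle \cdot, \cdot \rangle_0$ on $\fm$ and $\langle \cdot, \cdot \rangle_0$ on $\fp$; the pinching of this family is studied in \cite{Puttmann}.
Put
\[
e_a := \frac{J_a}{2 \sqrt{t}}, \qquad \tau := \frac{t}{16}, \qquad \beta := \frac{1}{2\sqrt{t}} - \sqrt{\tau}.
\]
Tensor fields are $H$-equivariant functions on $G$. For $Y \in \fm \oplus \fp$, we have $\nabla_Y h = Yh + \cA_Y h$, where $Yh$ is the derivative along the left-invariant field $Y$, and the skew-symmetric map $\cA_Y$ acts as a derivation.
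For $U, V \in \fp$, Koszul's formula gives
\begin{equation} \label{eq: nomizu}
    \cA_{e_a} e_b = 0, \qquad \cA_{e_a} U = \beta J_a U, \qquad \cA_U e_a = - \sqrt{\tau} J_a U, \qquad \cA_U V = \sqrt{\tau} \sum_a \langle J_a U, V \rangle e_a.
\end{equation}
The curvature is $R(X, Y) = [\cA_X, \cA_Y] - \cA_{[X, Y]_{\fm \oplus \fp}} - \ad [X, Y]_\fh$. For $a \neq b$ and for orthonormal $U, V \in \fp$, this gives
\begin{equation} \label{eq: berger curvature}
\begin{gathered}
    \sec(e_a, e_b) = \frac1t, \qquad \sec(e_a, U) = \tau, \qquad \sec(U, V) = \frac12 + \frac32 \langle IU, V \rangle^2 - 3 \tau \sum_c \langle J_c U, V \rangle^2, \\
    R(e_a, e_b) U = 2 R(e_a, U) e_b = \left( 2\tau - \frac12 \right) J_a J_b U.
\end{gathered}
\end{equation}
The Ricci eigenvalues are therefore $4/t + 8 \tau$ on $\fm$ and $5 - 10 \tau$ on $\fp$. They agree when $72 \tau^2 - 20 \tau + 1 = 0$.
From now on, we fix the Einstein metric given by
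\begin{equation} \label{eq: value of tau}
    \tau = \frac{5 - \sqrt{7}}{36} = 0.06539\ldots, \qquad \text{for which} \quad t = 1.0463\ldots, \quad \beta^2 = 0.05432\ldots, \quad \frac4t = 5 - 18\tau.
\end{equation}

\begin{lemma} \label{lemma: positive}
The metric $g_t$ has positive sectional curvature.
\end{lemma}

\begin{proof}
Let $X = A + U$ and $Y = A' + V$, with $A, A' \in \fm$ and $U, V \in \fp$. Put $x := [A, A']$ and $y := [U, V]_\fh$.
The curvature formula for a bi-invariant metric rescaled along a subalgebra (cf.~\cite{GZ}), together with O'Neill's formula, gives
\[
g_t(R(X, Y) Y, X) = \frac{t^2}{4} \|[A, V] + [U, A']\|_0^2 + t \|x\|_0^2 + t(3 - t) \langle x, y \rangle_0 + \|y\|_0^2 + \left( 1 - \frac{3t}{4} \right) \|[U, V]_\fm\|_0^2.
\]
The quadratic form in $(x, y)$ has discriminant $t(t-1)^2(t-4) < 0$, and $t < 4/3$.
The right-hand side is thus positive unless $[X, Y] = 0$.
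Since the normal homogeneous metric $g_1$ has positive curvature \cite{BergerHomogeneous}, this happens only if $X$ and $Y$ are linearly dependent.
\end{proof}

We next compute the algebraic parts of $\Delta_E$.
Write $u \odot v := u \otimes v + v \otimes u$, and put $\Phi(U) := \sum_a e_a \odot J_a U$ for $U \in \fp$.
The $H$-module $\Sym^2_0(\fm \oplus \fp)$ is the sum of seven inequivalent irreducible modules $V_j$, indexed by their real dimensions:
\begin{itemize}
    \item $V_1$ is spanned by $8 g_\fm - 5 g_\fp$, and $V_{14} = \Sym^2_0 \fm$;
    \item $V_8 = \Phi(\fp)$, and $V_{32}$ consists of the tensors $\sum_a e_a \odot U_a$ with $\sum_a J_a U_a = 0$;
    \item in $\Sym^2_0 \fp$, the $\gamma_a$ span $V_5$, the $I \gamma_a \gamma_b$ with $a < b$ span $V_{10}$, and $V_{20}$ consists of the tensors that anticommute with $I$.
\end{itemize}
Below, sums over $Y$ run over a $g_t$-orthonormal basis of $\fm \oplus \fp$.
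On each $V_j$, the Casimir operator of $(\fh, \langle \cdot, \cdot \rangle_0)$, the operator $\mathring{R}$ and the operator $-\sum_Y \cA_Y^2$ act by scalars $m_j$, $r_j$ and $a_j$, respectively. Their values are
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccccc}
 j & 1 & 14 & 8 & 32 & 5 & 10 & 20 \\ \hline
 m_j & 0 & 10 & 15/4 & 35/4 & 4 & 6 & 11 \\
 r_j & 5 - 23\tau & -1/t & 3 - 13\tau & 2\tau - 3/4 & 1 + 9\tau & 1 - 3\tau & 3\tau - 2 \\
 a_j & 26\tau & 16\tau & 5\beta^2 + 7\tau & 5\beta^2 + 17\tau & 16\beta^2 + 10\tau & 8\beta^2 + 10\tau & 12\beta^2 + 10\tau
\end{array}
\]

Let us justify the table.
The Casimir operator of $\mathfrak{sp}(2)$ equals $5/2$, $4$, $6$, $10$ and $15/2$ on its complex modules of dimensions $4$, $5$, $10$, $14$ and $16$. The centre of $\fh$ adds $5/4$ on $V_8$ and $V_{32}$, and $5$ on $V_{20}$.

For a diagonal tensor $h$, we have $\langle \mathring{R} h, h \rangle = \sum_{i \neq l} R_{ilil} h_i h_l$. With \eqref{eq: berger curvature} and \eqref{eq: nomizu}, this gives the first two columns.
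On $V_5$, $V_{10}$ and $V_{20}$, we have $I h I^{-1} = \epsilon h$ and $\sum_a J_a h J_a^{-1} = \theta h$, with $(\epsilon, \theta) = (1, -3)$, $(1, 1)$ and $(-1, -1)$. The same formulae then give
\[
r_j = -\tfrac12 + \tfrac32 \epsilon - 3 \tau \theta, \qquad a_j = (10 - 2\theta) \beta^2 + 10 \tau.
\]
Finally, for $h = \sum_a e_a \odot U_a$ in $V_8$ or $V_{32}$, we have $\sum_{a \neq b} \langle J_a J_b U_b, U_a \rangle = \theta' \sum_a \|U_a\|^2$, with $\theta' = -4$ or $\theta' = 1$. In this case, \eqref{eq: berger curvature} and \eqref{eq: nomizu} give
\[
r_j = -\tau + 3 \left( \tau - \tfrac14 \right) \theta', \qquad a_j = 5 \beta^2 + (15 + 2\theta') \tau.
\]

The operator $\Delta_E$ commutes with $G$, so we may treat one isotypic component at a time.
The centre of $G$ lies in $H$, and therefore only highest weights $(l_1 \geq \cdots \geq l_5) \in \Z^5$ with $\sum_i l_i = 0$ occur.
The corresponding Casimir eigenvalue is $\sum_i l_i^2 + 4(l_1 - l_5) + 2(l_2 - l_4)$.
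It equals $0$ for the trivial representation and $10$ for the adjoint one, and it is at least $16$ in all other cases.

\begin{lemma} \label{lemma: large representations}
On the trace-free tensors of an isotypic component with Casimir eigenvalue at least $16$, the operator $\Delta_E$ is positive definite.
\end{lemma}

\begin{proof}
Write $h = \sum_j h_j$, where $h_j$ takes values in $V_j$.
Since $1 < t < 1/0.95$, we have
\[
\sum_Y \|Y h_j\|_{L^2}^2 \geq 0.95 \, (16 - m_j) \|h_j\|_{L^2}^2.
\]
The $V_j$-component of $\nabla_Y h$ is $Yh_j + (\cA_Y h)_j$.
For $j \neq 1$, we estimate it by $\|x + y\|^2 \geq \frac23 \|x\|^2 - 2 \|y\|^2$, and for $j = 1$ by $\|x + y\|^2 \geq \frac34 \|x\|^2 - 3 \|y\|^2$.
As $\cA_Y V_1 \subset V_8$, we have $(\cA_Y h)_1 = (\cA_Y h_8)_1$.
It follows that $\langle \Delta_E h, h \rangle_{L^2} \geq \sum_j d_j \|h_j\|_{L^2}^2$, where
\[
d_1 = 11.4 - 2a_1 - 2r_1, \qquad d_8 = \tfrac{19}{30} (16 - m_8) - 3a_8 - 2r_8, \qquad d_j = \tfrac{19}{30} (16 - m_j) - 2a_j - 2r_j \ \text{ otherwise}.
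\]
By \eqref{eq: value of tau}, in the order of the table, these numbers exceed $1$, $3.6$, $1.2$, $3$, $1.3$, $2.5$ and $4.1$.
\end{proof}

The adjoint representation requires an exact computation.

\begin{lemma} \label{lemma: adjoint}
On the trace-free tensors of the adjoint isotypic component, the operator $\Delta_E$ is injective.
\end{lemma}

\begin{proof}
Fix $x_0 \in \mathfrak{g}$, and let $x : G \to \mathfrak{g}$ be the function $A \mapsto \mathrm{Ad}(A^{-1}) x_0$, so that $Yx = -[Y, x]$.
Write $x_\fk = IS$, where $S = f \, \Id + S_5 + S_{10}$ is Hermitian and $S_j \in V_j$, and put $N := I x_\fp$.
For $U \in \fp$, we have
\begin{equation} \label{eq: derivatives}
\begin{gathered}
    UN = -SU, \qquad US = \tfrac12 (U \odot N + IU \odot IN) + \langle U, N \rangle \Id, \\
    e_a N = -\frac{J_a N}{2\sqrt{t}}, \qquad e_a S = -\frac{[J_a, S]}{2\sqrt{t}}.
\end{gathered}
\end{equation}
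In particular, $Uf = \frac54 \langle U, N \rangle$ and $US_j = \frac14 \sum_\Gamma \langle \Gamma U, N \rangle \Gamma$, where $\Gamma$ runs over the basis of $V_j$ given above.

By Frobenius reciprocity, the equivariant maps from $\mathfrak{g}$ to trace-free symmetric tensor fields form a five-dimensional space. A basis is given by the maps sending $x_0$ to
\[
h_1 := f (8 g_\fm - 5 g_\fp), \qquad h_5 := S_5, \qquad h_{10} := S_{10}, \qquad h_8 := \Phi(N), \qquad h_8' := \Phi(IN).
\]
On a tensor with values in $V_j$, we have $\Delta_E = -\sum_Y Y^2 + a_j - 2r_j + \cC$, where $\cC h := -2 \sum_Y \cA_Y (Yh)$.
By \eqref{eq: derivatives}, $-\sum_Y Y^2$ acts on $f$, $S_5$, $S_{10}$ and $N$ by $10$, $2 + 4/t$, $2 + 2/t$ and $5 + 5/(4t)$, respectively.

To compute $\cC$, observe that \eqref{eq: nomizu} gives $\cA_U g_\fm = -\sqrt{\tau} \, \Phi(U)$, and $\cA_U h = \sqrt{\tau} \sum_a e_a \odot h J_a U$ for $h \in \Sym^2 \fp$.
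Moreover, $\sum_\Gamma \Gamma J_a \Gamma$ equals $-3J_a$ for $V_5$ and $2J_a$ for $V_{10}$.
For an endomorphism $E$ of $\fp$ equal to $S$ or $IS$, and an orthonormal basis $(U_i)$ of $\fp$, we also have
\[
\sum_i \cA_{U_i} \Phi(E U_i) = \sqrt{\tau} \Big( 2 (\tr E) g_\fm - \sum_a J_a (E + E^\top) J_a^{-1} \Big).
\]
With $\nu := \beta/\sqrt{t} = 1/(2t) - 1/4$, these identities and \eqref{eq: derivatives} yield
\begin{gather*}
    \cC h_1 = \tfrac{65}{2} \sqrt{\tau} \, h_8, \qquad \cC h_5 = -16 \nu h_5 + \tfrac32 \sqrt{\tau} \, h_8, \qquad \cC h_{10} = -8 \nu h_{10} - \sqrt{\tau} \, h_8, \\
    \cC h_8 = 3 \nu h_8 + \sqrt{\tau} \, (4 h_1 + 12 h_5 - 4 h_{10}), \qquad \cC h_8' = 3 \nu h_8'.
\end{gather*}

We now add up the terms, using $\beta^2 = 1/(4t) - 1/4 + \tau$ and $4/t = 5 - 18\tau$.
We find that $\Delta_E h_8' = (2 + 20 \tau) h_8'$, and that the matrix of $\Delta_E$ in the basis $(h_1, h_5, h_{10}, h_8)$ is
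\[
\begin{pmatrix}
    72 \tau & 0 & 0 & 4 \sqrt{\tau} \\
    0 & 8 \tau & 0 & 12 \sqrt{\tau} \\
    0 & 0 & 24 \tau & -4 \sqrt{\tau} \\
    \frac{65}{2} \sqrt{\tau} & \frac32 \sqrt{\tau} & -\sqrt{\tau} & 2 + 20 \tau
\end{pmatrix}.
\]
Its determinant is $72 \cdot 8 \cdot 24 \cdot 20 \, \tau^3 (\tau - \frac19)$, which is not zero.
\end{proof}

As a check on this computation, the above matrix has the eigenvalue $20 \tau = 10 - 2\rho$. This is the eigenvalue that $\Delta_E$ must have on the trace-free Hessian of $f$.

\begin{proof}[Proof of Theorem \ref{th: berger}]
The metric given by \eqref{eq: value of tau} is Einstein, and it has positive curvature by Lemma \ref{lemma: positive}.
The trace-free part of the kernel of $\Delta_E$ is a finite-dimensional $G$-module. By Lemmas \ref{lemma: large representations} and \ref{lemma: adjoint}, it consists of invariant tensors.
These are the multiples of $8g_\fm - 5g_\fp$, on which $\Delta_E$ acts by $a_1 - 2r_1 = 72 \tau - 10 \neq 0$.
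\end{proof}

\end{document}
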